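\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\be}{\mathbf e}
\newcommand{\bk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title[Non-uniqueness for modified KP equations]
{Non-uniqueness below Lipschitz regularity for modified KP equations on
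$\mathbb T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the third- and fifth-order modified KP-I and KP-II equations
on any rectangular two-torus lose uniqueness immediately below Lipschitz
regularity in $x$. Arbitrarily close to every smooth solution there is a
continuum of continuous weak solutions with a common initial datum. They
have modulus of continuity $\abs h\,\abs{\log\abs h}^B$ in $x$ and lie in
$C_tH^{s,0}$ for every $s<1$. Each is a uniform limit of smooth solutions
and conserves the $L^2$ norm. Bounded solutions that are Lipschitz in $x$
are unique, so the exponent one is sharp on the H\"older scale. The proof
uses an infinite chain of resonant four-wave amplifiers, isolated from one
another by Galilean shears obtained from Pell's equation.
\end{abstract}

\keywords{Modified KP equations, nonuniqueness, ill-posedness,
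four-wave resonances, averaging}
\subjclass[2020]{35Q53, 35A02, 35B34}

\maketitle

\section{Introduction}

\subsection{Equation and constraints}

Let $d\in\{3,5\}$, $\kappa\in\{-1,1\}$, and
$\T^2=(\R/L_1\Z)_x\times(\R/L_2\Z)_y$, with arbitrary periods. We study
real solutions of
\begin{equation}\label{eq:mKP}
 \partial_tu+(-1)^{(d+1)/2}\partial_x^du
 +\kappa\partial_x^{-1}\partial_y^2u\pm\partial_x(u^3)=0.
\end{equation}
This is modified KP-I when $\kappa=-1$ and modified KP-II when $\kappa=1$.
Either sign of the nonlinearity is allowed. All functions have mean zero
in $x$. Their Fourier coefficients are therefore indexed by
$k=(n,m)\in\Z^2$ with $n\neq0$, and $\partial_x^{-1}$ is a Fourier
multiplier.

Throughout, $C_tX$ stands for $C([0,T];X)$, and $H^{s,0}$ is the $L^2$-based
space with Fourier weight $\abs n^s$. The scaling-critical exponent on this
scale is $s=1/2$ for $d=3$ and $s=0$ for $d=5$.

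\subsection{Cauchy theory and nonuniqueness}

The energy method solves equations of KP type locally in $H^s$ for $s>2$,
without using dispersion~\cite{IN}. In several settings dispersion gives
much more. Periodic quadratic KP-II is well posed in $L^2$~\cite{Bourgain}
and slightly below~\cite{HST}. On $\R^2$, the modified equations were
treated by Kenig--Ziesler~\cite{KZ}. Gr\"unrock~\cite{Gruenrock} reached
spaces arbitrarily close to $H^{1/2,0}$ for third-order modified KP-II.
For $d=3$, solutions of \eqref{eq:mKP} that do not depend on $y$ solve
periodic modified KdV, which is unconditionally well posed in
$H^{1/3}$~\cite{MPV}. For \eqref{eq:mKP} itself on the torus, Bozgan proved
local well-posedness of third-order modified KP-I for small data of higher
regularity~\cite{Bozgan}.

The closest nonuniqueness result is due to Radu~\cite{Radu}. He
used convex integration to construct nonzero solutions of \eqref{eq:mKP}
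with zero data in $C_tH^{s,0}$ for $s<1/2$ and in $C_tL^p$ for $p<3$. These
solutions are singular: the cube is defined by a Fourier series, and the
exponents stop where the ordinary product becomes available. Singular
solutions of other dispersive equations were constructed by
Christ~\cite{Christ} and by Gismondi--Ma--Pathak--Radu~\cite{GMPR}. The
latter authors conjecture that, for generalized KdV, uniqueness begins at
the product threshold.

Two questions remain for \eqref{eq:mKP}. At what regularity does
uniqueness actually begin? Can it be restored by admitting only limits of
smooth solutions? We answer the first on the H\"older scale in $x$, and the
second in the negative.

\subsection{Main results}

\begin{definition}[Weak solution]
A weak solution of \eqref{eq:mKP} is a bounded real function
$u\in C_tL^2$, with mean zero in $x$, that satisfies the equation in
distributions on $(0,T)\times\T^2$.
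\end{definition}

For $B>0$, let $\A_B$ be the Wiener space with norm
\[
 \norm f_{\A_B}=\sum_{n\neq0,\,m}
 \frac{\abs n}{\log^B(2+\abs n)}\abs{\widehat f(n,m)}.
\]
It embeds in $C(\T^2)$ and in $H^{s,0}$ for every $s<1$. Since
$\abs{e^{inh}-1}\leq\min\{2,\abs{nh}\}$, its elements satisfy
\begin{equation}\label{eq:modulus}
 \abs{f(x+h,y)-f(x,y)}
 \lesssim\norm f_{\A_B}\,\abs h\,\abs{\log\abs h}^B,
 \qquad\abs h\leq\tfrac12.
\end{equation}

\begin{theorem}[Nonuniqueness below Lipschitz regularity]\label{thm:main}
There is an absolute constant $B$ with the following property. Let
$\bar u$ be a smooth solution of \eqref{eq:mKP} on $[0,T]$, and let
$\eps>0$. There are a datum $f\in\A_B$ and weak solutions
\[
 u^\theta\in C_t\A_B,\qquad u^\theta(0)=f,\qquad\theta\in[0,1],
\]
such that:
\begin{enumerate}[label=\textup{(\roman*)}]
 \item $\norm{u^\theta-\bar u}_{C_t\A_B}<\eps$ for every $\theta$;
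 \item if $\theta\neq\theta'$, then $u^\theta$ and $u^{\theta'}$ differ on
 every interval $[0,t]$ with $t>0$;
 \item each $u^\theta$ is the limit in $C_t\A_B$ of smooth solutions of
 \eqref{eq:mKP}, and hence conserves the $L^2$ norm.
\end{enumerate}
\end{theorem}

One may take $\bar u=0$ and any $T$, so the conclusion holds for
arbitrarily small data. The complementary uniqueness statement is the
classical energy estimate.

\begin{proposition}[Uniqueness at Lipschitz regularity]\label{prop:unique}
Two weak solutions with the same datum and with
$\partial_xu\in L^1_tL^\infty_{x,y}$ coincide.
\end{proposition}

\begin{corollary}\label{cor:sharp}
The following statements hold for each of the equations \eqref{eq:mKP}.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item Let $0<\alpha\leq1$. Weak solutions in $L^\infty_{t,y}C^{0,\alpha}_x$
 are determined by their data if and only if $\alpha=1$.
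 \item Let $s<1$ and $T>0$. No continuous map from a nonempty open subset
 of $H^{s,0}$ to $C_t\mathcal D'$ agrees with the classical solution, for as
 long as the latter exists, at every smooth datum.
\end{enumerate}
\end{corollary}

Thus dispersion does not lower the H\"older threshold for uniqueness on the
torus. In $H^{s,0}$, nonuniqueness persists half a derivative above scaling
for $d=3$ and a full derivative above scaling for $d=5$. By
Corollary~\ref{cor:sharp}(ii), restricting uniqueness to an auxiliary space
cannot restore well-posedness.

The results are anisotropic. The solutions are continuous in $y$, but we
obtain no modulus of continuity in that variable. In contrast
with~\cite{Radu}, their datum is not zero. We make no claim about
$H^{s,0}$ with $s\geq1$, the plane, or the quadratic equations.

\subsection{Amplifiers and transverse frequencies}

Take four frequencies with $k_1+k_2=k_3+k_4$ whose temporal frequencies
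nearly satisfy the same relation. Suppose that $k_1,k_2,k_3$ have
$x$-frequency of order $N$ and that $k_4$ has $x$-frequency of order one.
If the waves at $k_3$ and $k_4$ have amplitudes $P$ and $A$, then small
waves at $k_1$ and $k_2$ grow at a rate comparable to $NPA$. We call this an
amplifier. It gains a power of $N$ in a short time even when $A$ and $NP$
are only powers of $\log N$. This explains the regularity in
Theorem~\ref{thm:main}.

We arrange infinitely many amplifiers in a chain. The $q$th one acts near
time $2^{-q}$, and a second, weak four-wave interaction then passes its
output to amplifier $q-1$. The waves at $k_3$ and $k_4$ come from the
initial datum. The amplified waves are absent initially, since each is
seeded by the next. The size $\theta$ of the signal is therefore not
recorded in the datum.

Each amplifier must be switched off after use. For this we produce the wave
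at $k_4$ as a short pulse, through the unforced evolution of small auxiliary
waves. All other interactions must be negligible, although the growth rates
are unbounded. Here we use Galilean shears, which change the slope $m/n$
of a frequency at no cost in $\A_B$. The resonance function of four waves
depends on their slopes through a binary quadratic form. When the null
lines of this form are irrational, Pell's equation gives configurations
with the same resonance function and arbitrarily large slopes. The same
irrationality excludes every unwanted resonance.

Parametric amplification combined with transfer from infinite frequency
was used for linear hyperbolic equations by
Colombini--Jannelli--Spagnolo~\cite{CJS}. Cascades from infinite frequency
also underlie~\cite{Christ} and the work on Navier--Stokes and its dyadic
models in~\cite{Palasek,CP,CDP}. Prescribed networks of interacting modes
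appear in~\cite{CKSTT,Tao}. Our averaging argument follows the method of
Schochet~\cite{Schochet} and Joly--M\'etivier--Rauch~\cite{JMR}.

\section{Energy estimates and pulse profiles}

\subsection{The renormalized equation}

Rescale the variables, and reflect $x$ if the nonlinearity has the negative
sign. Then $L_1=L_2=2\pi$, and \eqref{eq:mKP} becomes
\[
 \partial_tu=i\omega(D)u-\partial_x(u^3),\qquad
 \omega(n,m)=an^d+\gamma\frac{m^2}n,\qquad a\gamma\neq0.
\]
The mean $M(u)=\sum_k\abs{\widehat u(k)}^2$ of $u^2$ is constant along smooth
solutions. Replacing $u$ by $u(t,x+3M(u)t,y)$ gives the case $F=0$ of
\begin{equation}\label{eq:ren}
 \partial_tu=i\omega(D)u-\partial_x\bigl(u^3-3M(u)u\bigr)+F.
\end{equation}
We work with \eqref{eq:ren} until the end of the proof.

We describe a function by its amplitudes
$u(t,k)=e^{-it\omega(k)}\widehat u(t,k)$, denoted by the same letter. They
satisfy $u(t,-k)=\overline{u(t,k)}$. Equation~\eqref{eq:ren} reads
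$\dot u=\cN(u)+F$, where
\begin{equation}\label{eq:N}
 \begin{gathered}
 \cN(u)(k)=-in\sum_{k_1+k_2+k_3=k}e^{it\Phi}u(k_1)u(k_2)u(k_3)
 +3inM(u)u(k),\\
 \Phi=\omega(k_1)+\omega(k_2)+\omega(k_3)-\omega(k).
 \end{gathered}
\end{equation}

The dispersive term is skew-adjoint and commutes with derivatives. The
energy method for symmetric hyperbolic systems~\cite[Chapter~2]{Majda}
therefore applies on any torus $\T^D$ and for any real odd symbol, with
constants independent of the symbol. For an integer $s>D/2+1$ and
$F\in L^1_tH^s$, there is a local solution in $C_tH^s$, and
\begin{equation}\label{eq:tame}
 \frac d{dt}\norm u_{H^s}\leq
 C\norm u_{W^{1,\infty}}^2\norm u_{H^s}+\norm F_{H^s}.
\end{equation}
The solution continues for as long as it is bounded in $W^{1,\infty}$. Two
such solutions satisfy
\begin{equation}\label{eq:difference}
 \frac d{dt}\norm{u-u'}_{L^2}\leq C\norm{u-u'}_{L^2}+\norm{F-F'}_{L^2},
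\end{equation}
with $C$ depending on their $W^{1,\infty}$ norms. The same local theory
applies to finitely many equations coupled through the terms
\eqref{eq:coupling} below, which lose no derivatives.

\subsection{Profiles and four-wave coupling}

A \emph{profile} is an array $W(j,\mu)$, $j\in\Z\setminus\{0\}$,
$\mu\in\Z$, with $W(-j,-\mu)=\overline{W(j,\mu)}$. Put
\[
 \norm W^2=\sum_{j\geq1,\,\mu}(j^2+\mu^2)^6\abs{W(j,\mu)}^2,\qquad
 W_j=W(j,0),\qquad\abs W_\infty=\sup_j\abs{W_j}.
\]
We call $W$ \emph{flat} if it vanishes for $\mu\neq0$, and identify flat
profiles with sequences $(W_j)_{j\geq1}$. Products of flat profiles are
taken termwise. The flat profile $\be=(1,0,0,\ldots)$ has norm one.

For $k=(n,m)$ with $n\geq1$, let $\cG_kW$ have amplitude $W(j,\mu)$ at
$jk+(0,\mu)$, and amplitude zero elsewhere. Then
\begin{equation}\label{eq:Wiener}
 \norm{\cG_kW}_{\A_B}\leq C\frac n{\log^B(2+n)}\norm W.
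\end{equation}
The phase $\Phi$ is unchanged by the shears $(n,m)\mapsto(n,m+Vn)$. Hence
$\cN(\cG_kW)=\cG_k\cN_n(W)$, where $\cN_n$ does not depend on $m$ and
preserves flatness. If $\dot W=\cN_n(W)+F$, the energy estimate and Young's
inequality give
\begin{equation}\label{eq:profile}
 \frac d{dt}\norm W\leq Cn\norm W^3+\norm F,\qquad
 \sum_{j,\mu}\abs j\,\abs{\cN_n(W)(j,\mu)}\leq Cn\norm W^3.
\end{equation}

A \emph{quartet} is a tuple $(k_1,k_2,k_3,k_4)$ of frequencies
$k_l=(n_l,m_l)$ with $n_l\geq1$ and $k_1+k_2=k_3+k_4$. Set
\[
 \Omega_j=\omega(jk_3)+\omega(jk_4)-\omega(jk_1)-\omega(jk_2).
\]
Place profiles $W^l$ at the frequencies $k_l$. The terms of \eqref{eq:N}
that come from the relations $jk_1+jk_2=jk_3+jk_4$ are the flat profiles
\begin{equation}\label{eq:coupling}
 \begin{aligned}
 F^1&=n_1g\overline{W^2},&
 F^3_j&=-6ijn_3e^{-i\Omega_jt}W^1_jW^2_j\overline{W^4_j},\\
 F^2&=n_2g\overline{W^1},&
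 F^4_j&=-6ijn_4e^{-i\Omega_jt}W^1_jW^2_j\overline{W^3_j},
 \end{aligned}
\end{equation}
where $g_j=-6ije^{i\Omega_jt}W^3_jW^4_j$. In particular,
\begin{equation}\label{eq:couplingbound}
 \norm{F^3}+\norm{F^4}\leq6(n_3+n_4)\abs{W^1}_\infty\norm{W^2}
 \bigl(\norm{W^3}+\norm{W^4}\bigr).
\end{equation}

\subsection{Pulses and switches}

Fix $T$ and an integer $n_*\geq8\abs\gamma T/\pi$. Outside the proof of
Proposition~\ref{prop:averaging} and the base case of the induction,
constants depend only on $a,\gamma,d,T,n_*$.

\begin{lemma}\label{lem:pulse}
Let $\Lambda$ be sufficiently large and put $A=\Lambda^{-180}$. Let
$\psi\in C_c^\infty((0,T);\mathbb C)$ satisfy $\norm\psi_{C^2}\leq\Lambda$.
There is a finitely supported profile $W^{\mathrm{in}}$ with the following
property. Suppose that, on an interval $[0,T']\subset[0,T]$,
\[
 \dot W=\cN_{n_*}(W)+F,\qquad W(0)=W^{\mathrm{in}},\qquad
 \int_0^{T'}\norm F\,dt\leq A\Lambda^{-2}.
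\]
Then $\norm W\leq\Lambda^{-1}$ and
$\abs{W_1-A\psi}\leq A\Lambda^{-1}$ on $[0,T']$.
\end{lemma}

\begin{proof}
Put $\tau_\mu=-2\gamma\mu/n_*$. The functions $e^{i\tau_\mu t}$,
$\mu\in3+8\Z$, form an orthogonal basis on
$[0,\pi n_*/(8\abs\gamma)]$, which contains $[0,T]$. Thus
$\psi=\sum\psi_\mu e^{i\tau_\mu t}$ with
$\abs{\psi_\mu}\leq C\Lambda\mu^{-2}$. The sum $\psi^\circ$ over
$\abs\mu\leq\Lambda^3$ differs from $\psi$ by at most $C\Lambda^{-2}$.

Let $b=\Lambda^{-60}$. For $\mu\in3+8\Z$ with $\abs\mu\leq\Lambda^3$, set
\[
 W^{\mathrm{in}}(1,1)=W^{\mathrm{in}}(1,\mu)=b,\qquad
 W^{\mathrm{in}}(1,\mu+1)=-\frac{b\tau_\mu\overline{\psi_\mu}}{6n_*},
\]
and let all other entries with $j\geq1$ vanish. Then
$\norm{W^{\mathrm{in}}}\leq Cb\Lambda^{39/2}\leq\Lambda^{-40}$.

A cubic interaction of these entries reaches $(1,0)$ only if their
transverse indices satisfy $\mu_1+\mu_2=\mu_3$. Reduction modulo $8$ forces
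$\{\mu_1,\mu_2\}=\{1,\mu\}$ and $\mu_3=\mu+1$. The corresponding phase is
$\tau_\mu$, and there are six orderings. Hence
\[
 \cN_{n_*}(W^{\mathrm{in}})(1,0)
 =b^3\sum_{\abs\mu\leq\Lambda^3}i\tau_\mu\psi_\mu e^{i\tau_\mu t}
 =A\frac d{dt}\psi^\circ.
\]
By \eqref{eq:profile}, we have $\norm W\leq2\Lambda^{-40}$ and
$\norm{W-W^{\mathrm{in}}}_{\ell^1}\leq C\Lambda^{-120}$. Replacing $W$ by
$W^{\mathrm{in}}$ in the equation for $W_1$ therefore gives
\[
 \abs{W_1(t)-A(\psi^\circ(t)-\psi^\circ(0))}
 \leq C\Lambda^{-200}+A\Lambda^{-2}.
\]
Since $\psi(0)=0$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:switch}
Let $\Lambda$ and $A$ be as above, and consider a quartet with $n_4=n_*$.
Suppose that $\chi\in C_c^\infty((0,T))$ and $P>0$ satisfy
\[
 \norm{e^{-i\Omega_1t}\chi}_{C^2}\leq\Lambda,\qquad
 n_3P^2\leq A\Lambda^{-1}.
\]
There are finitely supported data $W^3(0)$ and $W^4(0)$, the first of them
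flat, with the following property. If
$\dot W^l=\cN_{n_l}(W^l)+F^l$ on $[0,T']$ for $l=3,4$, with flat forcing
and $\int_0^{T'}(\norm{F^3}+\norm{F^4})\,dt\leq PA\Lambda^{-2}$, then on
$[0,T']$
\[
 \norm{W^3}\leq P,\qquad\norm{W^4}\leq\Lambda^{-1},\qquad
 \norm{g-PA\chi\be}\leq CPA\Lambda^{-1}.
\]
\end{lemma}

\begin{proof}
Take $W^3(0)=iP\be/6$, and take $W^4(0)$ from Lemma~\ref{lem:pulse} with
$\psi=e^{-i\Omega_1t}\chi$. By \eqref{eq:profile}, $\norm{W^3}\leq P$ and
\[
 \sup_jj\abs{W^3_j(t)-W^3_j(0)}\leq C(n_3P^3+PA\Lambda^{-2})
 \leq CPA\Lambda^{-1}.
\]
Since $\norm{W^4}\leq1$, we may replace $W^3$ by $W^3(0)$ in $g$ with an
acceptable error. The result is $Pe^{i\Omega_1t}W^4_1\be$, and
Lemma~\ref{lem:pulse} finishes the proof.
\end{proof}

\section{Resonant quartets}

The \emph{slope} of $k=(n,m)$ is $m/n$. We write $k\sim k'$ if the two
frequencies have the same $x$-frequency and their slopes differ by an
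integer. A quartet is \emph{admissible} if $n_1n_2n_3n_4$ is not a square
and its four slopes are not all equal. Shearing a whole quartet by an
integer preserves admissibility and every $\Omega_j$.

\subsection{Separation of slopes}

\begin{lemma}\label{lem:Pell}
Let $(k_1,k_2,k_3,k_4)$ be admissible. There are quartets
$(k_1,k_2^\nu,k_3^\nu,k_4^\nu)$, $\nu\in\mathbb N$, with $k_l^\nu\sim k_l$
and with the same numbers $\Omega_j$, for which the following hold as
$\nu\to\infty$.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item The distance between any two of the four slopes tends to infinity,
 and $\abs{\zeta m_2^\nu+\zeta'm_3^\nu}\to\infty$ for every
 $(\zeta,\zeta')\in\Z^2\setminus\{0\}$.
 \item Consider four families of frequencies: those independent of $\nu$,
 the frequencies $jk_2^\nu$, the frequencies $jk_3^\nu$, and the frequencies
 $jk_4^\nu+(0,\mu)$. Fix three members with nonzero total $x$-frequency.
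 Their phase satisfies $\abs\Phi\to\infty$, unless
 \begin{enumerate}[label=\textup{(\alph*)}]
  \item all three belong to one family;
  \item two of them are opposite members of one family; or
  \item they are three of $jk_1,jk_2^\nu,-jk_3^\nu,-jk_4^\nu$ for some
  integer $j\neq0$.
 \end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_l$ be the slopes. Put $\tilde n=(n_1,n_2,-n_3,-n_4)$ and
\[
 \Pi=\Bigl\{w\in\R^4:w_1=0,\ \sum\tilde n_lw_l=0\Bigr\},\qquad
 Q(w)=\sum\tilde n_lw_l^2.
\]
The vector $w=(V_l-V_1)_l$ is a nonzero rational point of $\Pi$, and
\begin{equation}\label{eq:Omega}
 \Omega_j=-aj^d\sum\tilde n_l^d-j\gamma Q(w).
\end{equation}
For a triple $\xi$ of nonzero numbers, define
\[
 Q_\xi(z,z')=\Bigl(1+\frac{\xi_3}{\xi_2}\Bigr)z^2-2zz'
 +\Bigl(1+\frac{\xi_3}{\xi_1}\Bigr)z'^2.
\]
If three frequencies have $x$-frequencies $\xi_i$ and slopes $U_i$,
Lagrange's identity gives
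\begin{equation}\label{eq:Lagrange}
 \Phi=a\Bigl(\sum\xi_i^d-\Bigl(\sum\xi_i\Bigr)^d\Bigr)
 +\frac{\gamma\xi_1\xi_2}{\xi_1+\xi_2+\xi_3}Q_\xi(U_1-U_3,U_2-U_3).
\end{equation}
Let $(l_1,l_2,l_3,l_4)$ be any ordering of the four indices. Then
$(w_{l_1}-w_{l_3},w_{l_2}-w_{l_3})$ are coordinates on $\Pi$. In these
coordinates, the same identity gives
\begin{equation}\label{eq:Qcoordinates}
 Q=-\frac{\tilde n_{l_1}\tilde n_{l_2}}{\tilde n_{l_4}}Q_{\xi^0},\qquad
 \xi^0=(\tilde n_{l_1},\tilde n_{l_2},\tilde n_{l_3}).
\end{equation}
The discriminant of $Q_{\xi^0}$ is
$4\tilde n_{l_3}\tilde n_{l_4}/(\tilde n_{l_1}\tilde n_{l_2})$. It is
positive and is not a rational square. Thus $Q$ has two null lines, which
are irrational and Galois conjugate.

By Pell's equation, there is an automorphism $\Gamma$ of the lattice
$\Pi\cap\Z^4$ that preserves $Q$ and has eigenvalues $\tau>1$ and
$\tau^{-1}$. Its eigenlines are the null lines. After replacing $\Gamma$ by
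a power, we may assume that it is the identity modulo a common denominator
of $w$. Then $\Gamma^\nu w-w\in\Z^4$. Let $k_l^\nu$ have $x$-frequency $n_l$
and slope $V_1+(\Gamma^\nu w)_l$. These frequencies form a quartet with
$k_l^\nu\sim k_l$, and \eqref{eq:Omega} is unchanged.

We have $\Gamma^\nu w=\tau^\nu w^++\tau^{-\nu}w^-$, where $w^+$ is a nonzero
point of an irrational line. Hence every nonzero rational linear form on
$\Pi$ tends to infinity in absolute value along $\Gamma^\nu w$. This
proves (i).

For (ii), note that a member of family $l$ has slope
$V_1+(\Gamma^\nu w)_l+o$, where the offset $o$ is a rational constant. The
offset vanishes in families $2$ and $3$.

Suppose first that members $1$ and $2$ lie in one family and member $3$ in
another. Then $U_i-U_3=D+c_i$ for $i=1,2$, with $\abs D\to\infty$ and $c_i$
constant. We obtain
\[
 \xi_1\xi_2Q_\xi=\xi_3(\xi_1+\xi_2)D^2
 +2\xi_3(\xi_1c_1+\xi_2c_2)D+O(1).
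\]
This tends to infinity in absolute value unless $\xi_1=-\xi_2$ and
$c_1=c_2$, which is case (b).

Suppose next that the members lie in distinct families $l_1,l_2,l_3$. The
form in \eqref{eq:Lagrange} is then $Q_\xi(\Gamma^\nu w+c)$, in the
coordinates of \eqref{eq:Qcoordinates}, where $c=(o_1-o_3,o_2-o_3)$. If
$Q_\xi(w^+)\neq0$, it has size $\tau^{2\nu}$. Otherwise the rational form
$Q_\xi$ vanishes on both null lines and is proportional to $Q_{\xi^0}$. The
middle coefficients agree, so the forms are equal and $\xi=j\xi^0$.
At least one of the three families is family $2$ or $3$. Hence $j$ is an
integer and one offset is zero.

In this last situation $Q_\xi(\Gamma^\nu w)$ is constant. If $c\neq0$, the
cross term in $Q_\xi(\Gamma^\nu w+c)$ is a nonzero rational linear form in
$\Gamma^\nu w$, and $\abs\Phi\to\infty$. If $c=0$, all offsets vanish, which
is case (c).
\end{proof}

\subsection{Amplifier and transfer quartets}

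Let $\varsigma\in\{-1,1\}$ be the sign of $a\gamma$. The first lemma gives
nearly resonant quartets on every torus, with no Diophantine assumption on
$a/\gamma$.

\begin{lemma}\label{lem:amplifier}
For every sufficiently large integer $e$, there is an admissible quartet
with $\abs{\Omega_1}\leq1$ and with $x$-frequencies
\[
 n_*(N+e,\,N-e,\,2N-1,\,1),\qquad N=2e^2+\varsigma.
\]
\end{lemma}

\begin{proof}
Take the $y$-frequencies to be $(X+Y,X,2X+Y,0)$. Then
$\Omega_1=(\gamma/n_*)(\mathcal T-\mathcal Q)$, where
\begin{align*}
 \mathcal T&=\frac{an_*^{d+1}}\gamma
 \bigl((2N-1)^d+1-(N+e)^d-(N-e)^d\bigr),\\
 \mathcal Q&=\frac{(X+Y)^2}{N+e}+\frac{X^2}{N-e}-\frac{(2X+Y)^2}{2N-1}.
\end{align*}
For large $e$, the number $\mathcal T$ has sign $\varsigma$, and
$\abs{\mathcal T}\leq CN^5$.

Put $\Delta=(2N-1)(N^2-e^2)$. The form $\mathcal Q$ has determinant
$-1/\Delta$, and its coefficient of $X^2$ is
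$(4e^2-2N)/\Delta=-2\varsigma/\Delta$. Completing the square gives
\[
 \varsigma\mathcal Q=\frac{Y^2}2-\frac2\Delta(X+cY)^2
\]
for some real $c$. Choose $Y=\lceil\sqrt{2\abs{\mathcal T}}\,\rceil$. Then
$E=Y^2/2-\abs{\mathcal T}$ lies in $[0,CN^{5/2}]$. Choose an integer $X$
with $\abs{X+cY-\sqrt{\Delta E/2}}\leq1$. It follows that
\[
 \abs{\mathcal T-\mathcal Q}\leq C\bigl(\sqrt{E/\Delta}+1/\Delta\bigr)
 \leq CN^{-1/4}.
\]
The slopes are not all equal, since $m_4=0$ and $Y\neq0$. Finally, the
product of the $x$-frequencies is $n_*^4\Delta$, and
\[
 \Delta=\bigl(4e^3+(3\varsigma-1)e\bigr)^2+3e^2+2\varsigma-1
\]
lies strictly between two consecutive squares.
\end{proof}

If $e\equiv1\pmod5$, the first $x$-frequency in Lemma~\ref{lem:amplifier}
belongs to $n_*(3+\varsigma+5\Z)$. Any two such frequencies can be
connected by a second quartet.

\begin{lemma}\label{lem:transfer}
Let $k_1,k_2$ have $x$-frequencies $0<n_1\leq n_2$ in
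$n_*(3+\varsigma+5\Z)$. There is an admissible quartet
$(k_1,k_2',k_3,k_4)$ with $k_2'\sim k_2$, $n_4=n_*$, and
$\abs{\Omega_1}\leq Cn_2^5$.
\end{lemma}

\begin{proof}
Choose $k_2'\sim k_2$ with slope in $(V_1,V_1+1]$, and choose $k_4$ with
$n_4=n_*$ and $\abs{V_4-V_1}\leq1$. Put $k_3=k_1+k_2'-k_4$. Then
$\abs{V_3-V_1}\leq2$, and \eqref{eq:Omega} gives the bound for $\Omega_1$.
With $z=3+\varsigma\in\{2,4\}$, we have
\[
 n_1n_2n_3n_4/n_*^4\equiv z^2(2z-1)\equiv2\pmod5,
\]
so the product is not a square.
\end{proof}

\section{Averaging in the transverse frequency}

Consider two admissible quartets
\[
 (k_0,k_1,k_2,k_3),\qquad(k_1,k_4,k_5,k_6).
\]
Fix a smooth function $f$ and finitely supported profiles $W^l(0)$ for
$l=2,3,5,6$, flat for $l=2,5$. An \emph{input} is a Lipschitz function $p$
from $[0,T]$ to the flat profiles, with respect to $\norm\cdot$. The
\emph{limit system} with input $p$ is
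\begin{equation}\label{eq:limit}
 \begin{aligned}
 \dot v&=\cN(v)+\cG_{k_0}F^0,&&v(0)=f,\\
 \dot W^l&=\cN_{n_l}(W^l)+F^l+\mathbf 1_{\{l=1\}}\dot p,
 &&1\leq l\leq6,
 \end{aligned}
\end{equation}
with $W^1(0)=p(0)$ and $W^4(0)=0$. Here $W^0_j=v(jk_0)$, and $F^l$ is the sum
of the terms \eqref{eq:coupling} over the quartets containing $k_l$. Each
quartet is read in the order listed. The profiles $W^1,W^2,W^4,W^5$ remain
flat. The system depends on $k_1,\ldots,k_6$ only through their
$x$-frequencies and the numbers $\Omega_j$.

\begin{proposition}\label{prop:averaging}
Let $\cP$ be a set of inputs with uniformly bounded Lipschitz norms.
Suppose that \eqref{eq:limit} has a solution on $[0,T]$ for every
$p\in\cP$, with $\norm v_{H^6}+\sum_{l=1}^6\norm{W^l}$ bounded uniformly in
$t$ and $p$. Let $\eta>0$, and let $\mathcal F$ be a finite set of
frequencies.

One can replace $k_1,\ldots,k_6$ by equivalent frequencies so that the
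following holds for every $p\in\cP$. The solution of
\[
 \dot u=\cN(u)+\cG_{k_1}\dot p,\qquad
 u(0)=f+\sum_{l=1}^6\cG_{k_l}W^l(0),
\]
exists on $[0,T]$ and is bounded in $H^6$ uniformly in $t$ and $p$. Moreover,
\begin{gather}
 \sum_k\abs n\,\Bigl|\Bigl(u-v-\sum_{l=1}^6\cG_{k_l}W^l\Bigr)(t,k)\Bigr|
 \leq\eta,\label{eq:average1}\\
 \sup_j\abs{u(t,jk_1)-W^1_j(t)}\leq\eta,\qquad
 \max_{k\in\mathcal F}\abs{u(t,k)-v(t,k)}\leq\eta.\label{eq:average2}
\end{gather}
\end{proposition}

\begin{proof}
We construct a sequence of choices of the frequencies. Constants in this
proof are independent of the choice, of $t$, and of $p$. All limits are
uniform in $t$ and $p$.

\subsubsection*{Choice of frequencies}

The amplitudes in \eqref{eq:limit} fall into seven groups. Group $0$
consists of the amplitudes $v(k)$. Group $l\geq1$ consists of the amplitudes
$W^l(j,\mu)$, with $\mu=0$ unless $l\in\{3,6\}$. We call the index of such an
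amplitude a \emph{label}. Its frequency is $k$ or $jk_l+(0,\mu)$,
respectively.

A triple of labels is \emph{retained} in each of three cases: all three lie
in one group; two are opposite labels of one group; or they are three of
the four labels in a relation $jk_0+jk_1-jk_2-jk_3=0$ or
$jk_1+jk_4-jk_5-jk_6=0$.

Put $\mathbf m=(m_1,m_2,m_4,m_5)$. We claim that there is a sequence of
choices, with the same limit system, along which:
\begin{enumerate}[label=\textup{(\Alph*)}]
 \item $\abs{\zeta\cdot\mathbf m}\to\infty$ for each
 $\zeta\in\Z^4\setminus\{0\}$, and the slopes of $k_0,\ldots,k_6$ move
 infinitely far apart;
 \item $\abs\Phi\to\infty$ for each triple of labels that is not retained
 and has nonzero total $x$-frequency.
\end{enumerate}

Apply Lemma~\ref{lem:Pell} to the first quartet, with index $\nu$. This
gives the claims that involve only groups $0,\ldots,3$. For each $\nu$, shear
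the second quartet by an integer so that it begins with $k_1^\nu$, and apply
the lemma to it, with index $\nu'$. All labels of groups $0,\ldots,3$ now
belong to its first family.

Fix a triple that is not retained and meets groups $4,5,6$. Any two distinct
labels of groups $0,\ldots,3$ have distinct frequencies when $\nu$ is large.
For such $\nu$ the triple falls under none of the exceptions (a)--(c), and
so $\abs\Phi\to\infty$ as $\nu'\to\infty$. The remaining parts of (A) follow
in the same way from Lemma~\ref{lem:Pell}(i). There are countably many
conditions, so a sufficiently rapid choice $\nu'=\nu'(\nu)$ gives (A) and
(B).

\subsubsection*{Lifting to a fixed torus}

Write points of $\Z^6$ as $\bk=(n,m,\zeta)$ with $\zeta\in\Z^4$, and put
$\pi\bk=(n,m+\zeta\cdot\mathbf m)$. For $l=1,2,4,5$, let $\bk_l=(n_l,0,\zeta)$,
where $\zeta$ is the basis vector that selects $m_l$. Set
\[
 \bk_0=(k_0,0),\qquad\bk_3=\bk_0+\bk_1-\bk_2,\qquad
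 \bk_6=\bk_1+\bk_4-\bk_5.
\]
These points are independent of $\nu$, and $\pi\bk_l=k_l$.

Let $\bar U$ be the array on $\Z^6$ with value $v(k)$ at $(k,0)$ and value
$W^l(j,\mu)$ at $j\bk_l+(0,\mu,0)$. Distinct labels occupy distinct points,
and $\bar U$ is bounded in $H^6(\T^6)$. For an array $U$ on $\Z^6$, let
$\pi_*U$ be its sum over the fibers of $\pi$. Then
$\pi_*\bar U=v+\sum\cG_{k_l}W^l$.

Define $\widetilde\cN(U)$ by \eqref{eq:N} on $\Z^6$, with $\omega\circ\pi$ in
place of $\omega$ and $M(\pi_*U)$ in place of $M(U)$. Then
$\pi_*\widetilde\cN(U)=\cN(\pi_*U)$. Bounded subsets of $H^6(\T^6)$ have
uniformly small tails in $\ell^1$. On such sets, (A) therefore gives
\begin{equation}\label{eq:mass}
 M(\pi_*U)-M(U)\longrightarrow0.
\end{equation}
Let $\mathbf p$ be the array with value $p_j$ at $j\bk_1$, and let $U$ solve
\[
 \dot U=\widetilde\cN(U)+\dot{\mathbf p},\qquad U(0)=\bar U(0).
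\]
The term containing $M(\pi_*U)$ is transport with a spatially constant
velocity. Thus local existence and \eqref{eq:tame} hold on $\T^6$, uniformly
in $\nu$.

\subsubsection*{The residual}

Put $\mathcal R=\widetilde\cN(\bar U)+\dot{\mathbf p}-\partial_t\bar U$, and
expand the cubic term over triples of labels. Triples within one group give
the cubic parts of $\cN(v)$ and $\cN_{n_l}(W^l)$. A pair of opposite labels
from one group, together with a label from another, gives a term that
cancels the corresponding part of $3inM(\bar U)\bar U$. The other retained
triples give exactly the terms $F^l$.

Hence $\mathcal R$ is the sum of $3in(M(\pi_*\bar U)-M(\bar U))\bar U$ and
of the terms $-ine^{it\Phi}c_1c_2c_3$ from triples that are not retained,
where the $c_i$ are amplitudes in \eqref{eq:limit}. Each fixed amplitude is
uniformly Lipschitz in time. By (B) and an integration by parts, the time
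integral of each fixed term tends to zero. The series
$\sum\abs n^2\abs{c_1c_2c_3}$ has uniformly small tails, by the $H^6$ bounds
in two dimensions. Together with \eqref{eq:mass}, this shows that
$Z(t)=\int_0^t\mathcal R$ satisfies
\begin{equation}\label{eq:Z}
 \sum_{\bk}\abs n\,\abs{Z(t,\bk)}\longrightarrow0.
\end{equation}

\subsubsection*{Energy estimate}

Work on the maximal time interval on which
$\norm{U-\bar U}_{H^5}\leq1$. There $U$ is bounded in $W^{1,\infty}(\T^6)$,
and hence in $H^6$ by \eqref{eq:tame}. Put $Y=U-\bar U-Z$ and regard all
arrays as functions on $\T^6$. Then $Y(0)=0$ and
\[
 \partial_tY=i(\omega\circ\pi)(D)Y-\partial_x\bigl(\varrho(Y+Z)\bigr)
 +3\bigl(M(\pi_*U)-M(\pi_*\bar U)\bigr)\partial_x\bar U,
\]
where $\varrho=U^2+U\bar U+\bar U^2-3M(\pi_*U)$ is bounded in $W^{1,\infty}$.
Pair this equation with $Y$ and integrate by parts in the term
$\partial_x(\varrho Y)$. By \eqref{eq:mass} and \eqref{eq:Z},
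\[
 \frac d{dt}\norm Y_{L^2}\leq C\norm Y_{L^2}+o(1).
\]
Thus $U-\bar U\to0$ in $L^2$, and in $H^5$ by interpolation. For large $\nu$
the maximal interval is therefore $[0,T]$.

The function $u=\pi_*U$ solves the stated problem. For fixed $\nu$ it is
bounded in $W^{1,\infty}(\T^2)$, uniformly in $p$. By
\eqref{eq:difference} and \eqref{eq:tame}, it is the $H^6$ solution and is
uniformly bounded in $H^6$. Convergence in $H^5(\T^6)$ gives
\eqref{eq:average1}.

Finally, by (A), a fixed label outside group $1$ eventually has a slope
different from that of $k_1$. A fixed label outside group $0$ eventually has
its frequency outside $\mathcal F$. Since the amplitudes have uniformly
small tails, \eqref{eq:average2} follows from the convergence just proved.
\end{proof}

\section{Amplification estimates}

\subsection{Parameters and inputs}

Set $K=10^4$ and $\beta=1+1/(3K)$. For $q\geq q_0$, with $q_0$ large, put
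\[
 \la_q=\exp(\beta^q),\quad\sigma_q=\la_q^{-3K},\quad S_q=\la_q^{-2K},\quad
 t_q=2^{-q},\quad\delta_q=4^{-q}.
\]
The $q$th amplifier will increase a signal from size $\sigma_q$ to size
$S_q$. We have
\begin{equation}\label{eq:ratios}
 \sigma_{q-1}=\la_{q-1}\sigma_q,\qquad S_{q-1}\leq\la_qS_q,
\end{equation}
and $C^q=\la_q^{o(1)}$ for every fixed $C$. Choose integers
$e_q\equiv1\pmod5$ with $e_q=\la_q^{1/2}+O(1)$, and set
\[
 N_q=n_*(2e_q^2+e_q+\varsigma)\simeq\la_q.
\]

For $\theta\in[0,1]$, let $\cP_q(\theta)$ be the set of inputs
\[
 p=\sigma_q(\theta\varphi\be+r),
\]
where $\varphi:[0,T]\to[0,1]$ is nondecreasing and equals one on $[t_q,T]$,
the profile $r$ is flat, and
\[
 \norm{r(0)}+\int_0^T\norm{\dot r}\,dt\leq\delta_q,\qquad
 \dot\varphi\leq\la_q,\qquad\norm{\dot r}\leq\la_q.
\]
Put $\cP_q=\bigcup_\theta\cP_q(\theta)$. The constant input
$\theta\sigma_q\be$ belongs to $\cP_q(\theta)$.

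\begin{definition}\label{def:stage}
A \emph{stage of order $q$} is a smooth function $f_q$ together with a
frequency $\ell_q$ of $x$-frequency $N_q$, with the following properties.
For every $p\in\cP_q$, the solution $u_q[p]$ of
\[
 \dot u=\cN(u)+\cG_{\ell_q}\dot p,\qquad u(0)=f_q+\cG_{\ell_q}p(0),
\]
exists on $[0,T]$ and is bounded in $H^6$ uniformly in $t$ and $p$. Moreover,
\begin{equation}\label{eq:port}
 \sup_j\abs{u_q[p](t,j\ell_q)}\leq
 \begin{cases}
 \la_q\sigma_q,&0\leq t\leq t_q,\\
 \la_qS_q,&0\leq t\leq T.
 \end{cases}
\end{equation}
\end{definition}

\subsection{The limit system at one step}

Suppose that a stage of order $q-1$ is given. Write $\la=\la_q$, and set
$f=f_{q-1}$ and $k_0=\ell_{q-1}$. Take the amplifier quartet
$(k_1,k_4,k_5,k_6)$ from Lemma~\ref{lem:amplifier} with $e=e_q$. After
shearing it by an integer, Lemma~\ref{lem:transfer} gives a transfer quartet
$(k_0,k_1,k_2,k_3)$. All $x$-frequencies are $O(\la)$, and
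\[
 n_0=N_{q-1},\qquad n_1=N_q,\qquad n_4=n_1(1+O(\la^{-1/2})).
\]
Denote the coefficient in \eqref{eq:coupling} by $g$ for the amplifier and
by $\tilde g$ for the transfer quartet. Thus
\begin{equation}\label{eq:forces}
 F^0=n_0\tilde g\overline{W^1},\qquad
 F^1=n_1g\overline{W^4}+n_1\tilde g\overline{W^0},\qquad
 F^4=n_4g\overline{W^1}.
\end{equation}

Fix a nonnegative $\chi\in C_c^\infty((1,3/2))$ with integral one. Put
\[
 \chi_q(t)=t_q^{-1}\chi(t/t_q),\qquad\tilde\chi_q(t)=\chi_q(t-t_q/2),\qquad
 \rho=\log(2\la^K).
\]
The function $\chi_q$ is supported in $(t_q,3t_q/2)$, and $\tilde\chi_q$ is
supported in $(3t_q/2,t_{q-1})$.

Choose $W^5(0),W^6(0)$ by applying Lemma~\ref{lem:switch} to the amplifier,
with the function $\chi_q$ and
\[
 \Lambda=16^q,\qquad A=\Lambda^{-180},\qquad P=\frac\rho{n_1A}.
\]
Choose $W^2(0),W^3(0)$ by applying it to the transfer quartet, with the
function $\tilde\chi_q$ and
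\[
 \tilde\Lambda=\la^{11},\qquad\tilde A=\tilde\Lambda^{-180},\qquad
 \tilde P=\frac{\sigma_{q-1}}{n_0\tilde AS_q}.
\]

We check the hypotheses of that lemma. The two $C^2$ norms are at most
$C8^q$ and $C2^q\la^{10}$. We have $P=\la^{-1+o(1)}$ and
$A\Lambda^{-1}=\la^{o(1)}$. By \eqref{eq:ratios},
$\tilde P\tilde A\simeq\la^{-K}$, so $\tilde P\simeq\la^{1980-K}$. Hence
both conditions on the amplitudes hold. The two thresholds for the forcing
satisfy
\begin{equation}\label{eq:thresholds}
 \min\{PA\Lambda^{-2},\,\tilde P\tilde A\tilde\Lambda^{-2}\}\geq\la^{-2K}.
\end{equation}

\begin{proposition}\label{prop:step}
Let $q_0$ be sufficiently large and $q>q_0$. For each $p\in\cP_q(\theta)$,
the limit system \eqref{eq:limit} has a solution on $[0,T]$, and
$v=u_{q-1}[p']$ for some $p'\in\cP_{q-1}(\theta)$. Moreover,
\begin{equation}\label{eq:sizes}
 \begin{gathered}
 \norm{W^1}+\norm{W^4}\leq6S_q,\qquad
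 \norm{W^2}\leq\tilde P,\qquad\norm{W^5}\leq P,\\
 \max\{\norm{W^3},\norm{W^6}\}\leq16^{-q},
 \end{gathered}
\end{equation}
and
\begin{equation}\label{eq:early}
 \abs{W^1(t)-p(t)}_\infty\leq C8^{-q}\sigma_q,\qquad0\leq t\leq t_q.
\end{equation}
\end{proposition}

\begin{proof}
For the local solution, define
\[
 p'(t)=\int_0^tF^0,\qquad\varphi'(t)=\int_0^t\tilde\chi_q,\qquad
 r'=\sigma_{q-1}^{-1}p'-\theta\varphi'\be,
\]
and put
\[
 Y=\norm{W^1}+\norm{W^4},\qquad R(t)=\rho\int_0^t\chi_q.
\]
Then $R=0$ on $[0,t_q]$, and $e^R\sigma_q=2S_q$ on $[3t_q/2,T]$.

We use a continuity argument. Assume that, on $[0,T']$,
\begin{equation}\label{eq:bootstrap}
 \begin{gathered}
 Y\leq\la S_q,\qquad\norm{W^l}\leq1\quad(l=2,3,5,6),\\
 \norm{\dot r'}\leq\la_{q-1},\qquad
 \int_0^{T'}\norm{\dot r'}\,dt\leq\delta_{q-1}.
 \end{gathered}
\end{equation}
These inequalities are strict at $T'=0$. We shall improve each of them.

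\subsubsection*{The preceding stage}

Extend $r'$ as a constant after $T'$. The resulting input
$\sigma_{q-1}(\theta\varphi'\be+r')$ belongs to $\cP_{q-1}(\theta)$. By
uniqueness, $v$ agrees on $[0,T']$ with the corresponding solution of the
preceding stage. In particular it is bounded in $H^6$. Equations
\eqref{eq:port} and \eqref{eq:ratios} give
$\abs{W^0}_\infty\leq\la^2\sigma_q$ for $t\leq t_{q-1}$, and
$\abs{W^0}_\infty\leq\la^2S_q$ for all $t$. Thus
\begin{equation}\label{eq:W0}
 \abs{W^0(t)}_\infty\leq\la^2e^{R(t)}\sigma_q.
\end{equation}
No other quantitative information about the preceding stage is used.

\subsubsection*{The switches}

By \eqref{eq:couplingbound}, $\norm{F^l}\leq C\la^{4-4K}$ for $l=2,3,5,6$.
In view of \eqref{eq:thresholds}, Lemma~\ref{lem:switch} applies to both
quartets. It gives the bounds for these four profiles in \eqref{eq:sizes}.
Since $\rho/\Lambda=o(8^{-q})$, it also gives
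\begin{gather}
 \norm{n_lg-\dot R\be}\leq8^{-q}\qquad(l=1,4),\label{eq:g}\\
 \Bigl\|n_0\tilde g-\frac{\sigma_{q-1}}{S_q}\tilde\chi_q\be\Bigr\|
 \leq C\la^{-11}\frac{\sigma_{q-1}}{S_q}.\label{eq:gtilde}
\end{gather}
In particular, $\norm{n_1\tilde g}\leq\la^{2-K}$. By \eqref{eq:W0}, the
feedback from the preceding stage satisfies
\begin{equation}\label{eq:feedback}
 \norm{n_1\tilde g\overline{W^0}}\leq\la^{4-K}e^R\sigma_q
 \leq8^{-q}e^R\sigma_q.
\end{equation}

\subsubsection*{Growth of the signal}

Combine \eqref{eq:profile}, \eqref{eq:forces}, \eqref{eq:g}, and
\eqref{eq:feedback}. Since $C\la Y^2\leq8^{-q}$, we obtain
\[
 \dot Y\leq(\dot R+2\cdot8^{-q})Y+\norm{\dot p}+8^{-q}e^R\sigma_q.
\]
Also $Y(0)+\int_0^T\norm{\dot p}\leq2\sigma_q$. Gronwall's inequality gives
\[
 Y\leq3e^R\sigma_q\leq6S_q.
\]
The equations for the individual amplitudes now become
\[
 \dot W^1_j=\dot R\,\be_j\overline{W^4_1}+\dot p_j+O(8^{-q}e^R\sigma_q),
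 \qquad
 \dot W^4_1=\dot R\,\overline{W^1_1}+O(8^{-q}e^R\sigma_q),
\]
uniformly in $j\geq1$. Since $R=0$ on $[0,t_q]$, this proves
\eqref{eq:early}.

The quantities $z_\pm=W^1_1\pm\overline{W^4_1}$ satisfy
\[
 \dot z_\pm=\pm\dot Rz_\pm+\dot p_1+O(8^{-q}e^R\sigma_q),\qquad
 z_\pm(0)=p_1(0).
\]
The function $\varphi$ reaches one before $R$ becomes positive. Hence, for
$t\geq t_q$,
\[
 \abs{e^{-R}z_+-\theta\sigma_q}\leq(\delta_q+C8^{-q})\sigma_q,\qquad
 \abs{z_-}\leq2\sigma_q+C8^{-q}S_q.
\]
Since $W^1_1=(z_++z_-)/2$, it follows that
\begin{equation}\label{eq:amplified}
 \abs{W^1_1(t)-\theta S_q}\leq2\delta_qS_q,\qquad t\geq3t_q/2.
\end{equation}

\subsubsection*{The output}

By \eqref{eq:forces} and \eqref{eq:gtilde},
\[
 \Bigl\|\dot r'-\tilde\chi_q\Bigl(\frac{\overline{W^1_1}}{S_q}-\theta\Bigr)
 \be\Bigr\|\leq C\la^{-11}.
\]
Estimate \eqref{eq:amplified} holds on the support of $\tilde\chi_q$.
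Therefore $\norm{\dot r'}\leq1$ and
\[
 \int_0^{T'}\norm{\dot r'}\,dt\leq3\delta_q<\delta_{q-1}.
\]
Every inequality in \eqref{eq:bootstrap} has now been improved, and all
components are bounded in $H^6$. The solution therefore extends to $[0,T]$,
and $p'\in\cP_{q-1}(\theta)$.
\end{proof}

\section{Iteration}

Fix $B$ so that $\beta^{B-1}\geq16^{181}$. Let $\bar v$ be the smooth
solution of \eqref{eq:ren} that corresponds to $\bar u$.

\begin{proposition}\label{prop:induction}
For every sufficiently large $q_0$, there are stages $(f_q,\ell_q)$,
$q\geq q_0$, with the following properties. The first stage satisfies
\begin{equation}\label{eq:base}
 \sup_{p\in\cP_{q_0}}\norm{u_{q_0}[p]-\bar v}_{C_t\A_B}\longrightarrow0
 \qquad\text{as }q_0\to\infty.
\end{equation}
For $q>q_0$ and $p\in\cP_q(\theta)$, there is $p'\in\cP_{q-1}(\theta)$ such
that:
\begin{enumerate}[label=\textup{(\roman*)}]
 \item $\norm{f_q-f_{q-1}}_{\A_B}\leq2^{-q}$ and
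 $\norm{u_q[p]-u_{q-1}[p']}_{C_t\A_B}\leq2^{-q}$;
 \item $\abs{u_q[p](t_q,\ell_q)-\theta\sigma_q}\leq2\delta_q\sigma_q$;
 \item $\abs{u_q[p](t,\ell_i)-u_{q-1}[p'](t,\ell_i)}\leq\delta_q\sigma_q$
 for $q_0\leq i<q$ and all $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $f_{q_0}=\bar v(0)$ and $\ell_{q_0}=(N_{q_0},0)$. For
$p\in\cP_{q_0}$, the change of datum and the forcing have size
$O(\sigma_{q_0})$ in $L^2$ and $L^1_tL^2$. They have size
$O(\la_{q_0}^6\sigma_{q_0})$ in $H^6$ and $L^1_tH^6$.

For as long as $u_{q_0}[p]$ stays within distance one of $\bar v$ in $H^5$,
estimates \eqref{eq:tame} and \eqref{eq:difference} give a uniform $H^6$
bound and
\[
 \norm{u_{q_0}[p]-\bar v}_{L^2}\leq C_{\bar v}\sigma_{q_0}.
\]
Interpolation shows that the $H^5$ distance tends to zero as
$q_0\to\infty$. This proves existence on $[0,T]$ and \eqref{eq:base}. Since
$\bar v$ is smooth, $\sup_{t,j}\abs{\bar v(t,j\ell_{q_0})}\leq\sigma_{q_0}$
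for large $q_0$. Thus \eqref{eq:port} holds.

Given the stage of order $q-1$, apply Proposition~\ref{prop:step}. Its
conclusions, together with the uniform $H^6$ bound of the preceding stage,
verify the hypotheses of Proposition~\ref{prop:averaging} for
$\cP=\cP_q$. Apply that proposition with $\eta=8^{-q}\sigma_q$ and
$\mathcal F=\{\ell_{q_0},\ldots,\ell_{q-1}\}$. With the frequencies it
provides, set
\[
 \ell_q=k_1,\qquad f_q=f_{q-1}+\sum_{l\in\{2,3,5,6\}}\cG_{k_l}W^l(0).
\]
Equations \eqref{eq:average2}, \eqref{eq:sizes}, and \eqref{eq:early} give
\eqref{eq:port}, (ii), and (iii).

For (i), combine \eqref{eq:Wiener} with \eqref{eq:sizes}. The profiles
$W^1,W^2,W^4$ contribute at most $\la_q^{-1}$ in $\A_B$. The profiles $W^3$
and $W^6$ have $x$-frequency $n_*$ and contribute $O(16^{-q})$. For $W^5$,
our choice of $B$ gives
\[
 \norm{\cG_{k_5}W^5}_{\A_B}\leq C\la_q\beta^{-qB}P
 \leq C\beta^{q(1-B)}16^{180q}\leq C16^{-q}.
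\]
Together with \eqref{eq:average1}, these bounds prove (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:induction}(i), $f_q$ converges in $\A_B$ to a
function $f$. Fix $\theta\in[0,1]$ and put
\[
 v_Q=u_Q[\theta\sigma_Q\be],\qquad Q>q_0.
\]
The input is constant, so $v_Q$ solves \eqref{eq:ren} with $F=0$. Its datum
$f_Q+\theta\sigma_Q\cG_{\ell_Q}\be$ is smooth and converges to $f$ in $\A_B$.
By \eqref{eq:tame}, $v_Q$ is smooth on $[0,T]$.

For $q_0\leq q<Q$, repeated use of Proposition~\ref{prop:induction} gives
inputs $p_q^Q\in\cP_q(\theta)$ with
\begin{equation}\label{eq:tail}
 \norm{v_Q-u_q[p_q^Q]}_{C_t\A_B}\leq2^{-q}.
\end{equation}
For fixed $q$, the functions $u_q[p]$, $p\in\cP_q$, are bounded in $C_tH^6$,
and their time derivatives are bounded in $L^\infty_tH^1$. They form a
precompact subset of $C_tH^5$, and hence of $C_t\A_B$. By \eqref{eq:tail},
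the sequence $(v_Q)$ is totally bounded in $C_t\A_B$. A subsequence
converges to a limit $v^\theta$, with $v^\theta(0)=f$.

Parts (ii) and (iii) of Proposition~\ref{prop:induction} give, for every
$q>q_0$,
\begin{equation}\label{eq:distinct}
 \abs{v^\theta(t_q,\ell_q)-\theta\sigma_q}
 \leq2\delta_q\sigma_q+\sum_{i>q}\delta_i\sigma_i\leq3\delta_q\sigma_q.
\end{equation}
Thus $v^\theta(t_q,\ell_q)/\sigma_q\to\theta$ as $q\to\infty$. Since
$t_q\to0$, the restriction of $v^\theta$ to any interval $[0,t]$ determines
$\theta$.

It remains to undo the renormalization. The functions
$v_Q(t,x-3M(v_Q)t,y)$ are smooth solutions of \eqref{eq:mKP}, and
$M(v_Q)\to M(f)$. Translations are isometric and strongly continuous on
$\A_B$. Along the subsequence, these solutions therefore converge in
$C_t\A_B$ to
\[
 u^\theta(t,x,y)=v^\theta(t,x-3M(f)t,y).
\]
The convergence is uniform, so $u^\theta$ is a weak solution. This proves
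(iii). The translation is the same for every $\theta$, so
\eqref{eq:distinct} gives (ii).

Finally, by \eqref{eq:base} and \eqref{eq:tail}, both
$\sup_\theta\norm{v^\theta-\bar v}_{C_t\A_B}$ and $M(f)-M(\bar u)$ tend to
zero as $q_0\to\infty$. Choosing $q_0$ large gives (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Part (i) follows from Theorem~\ref{thm:main}, \eqref{eq:modulus}, and
Proposition~\ref{prop:unique}.

For (ii), choose a smooth datum in the open set. Apply
Theorem~\ref{thm:main} to its classical solution, on a shorter time interval
if necessary. For small $\eps$, the datum $f$ lies in the open set. The
smooth solutions that approximate $u^0$ and $u^1$ have data converging to
$f$ in $H^{s,0}$. A continuous solution map would force $u^0=u^1$,
contradicting Theorem~\ref{thm:main}(ii).
\end{proof}

\appendix

\section{Uniqueness at Lipschitz regularity}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
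Let $w=u_1-u_2$ and $\varrho=u_1^2+u_1u_2+u_2^2$. Then
\[
 \partial_tw=i\omega(D)w-\partial_x(\varrho w).
\]
By hypothesis, $\partial_x\varrho\in L^1_tL^\infty$ and
$\partial_x(\varrho w)\in L^1_tL^2$. The function $e^{-it\omega(D)}w$ is
therefore absolutely continuous with values in $L^2$, and
\[
 \frac d{dt}\norm w_{L^2}^2=-\int_{\T^2}(\partial_x\varrho)w^2
 \leq\norm{\partial_x\varrho}_{L^\infty}\norm w_{L^2}^2.
\]
Since $w(0)=0$, Gronwall's inequality gives $w=0$.
\end{proof}

\end{document}
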